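\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algpseudocode}
\usepackage{hyperref}
\algtext*{EndWhile}\algtext*{EndIf}\algtext*{EndFor}\algtext*{EndProcedure}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Ex}{\mathbf E}
\DeclareMathOperator{\spine}{spine}
\DeclareMathOperator{\heavy}{heavy}

\title{Parametric and Kinetic Minimum Spanning Trees\\ in Subpolynomial Time per Change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to maintain the minimum spanning tree of an $n$-vertex graph whose edge weights are linear functions of time, while edges are inserted and deleted. Each update, and each change of the tree, takes $2^{O(\sqrt{\log n}\log\log n)}=n^{o(1)}$ expected amortized time. The best previous bound, from 1998, was $O(n^{2/3}\log n)$.

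As a consequence, the parametric minimum spanning trees of a graph with $m$ edges can be listed in $(m+K)\,n^{o(1)}$ expected time, where $K$ is the number of changes. This is optimal up to the factor $n^{o(1)}$. It lowers the worst-case bound for this problem from $O(mn\log n)$ to $mn^{1/3+o(1)}$.
\end{abstract}

\section{Introduction}

Suppose that each edge $e$ of a connected graph has a weight $w_e(t)=a_et+b_e$. As $t$ increases, the minimum spanning tree (MST) goes through a sequence of {\em swaps}, in which one edge replaces another. The {\em parametric} MST problem, whose study goes back to Gusfield~\cite{Gus}, is to compute this sequence. In the {\em kinetic} MST problem~\cite{AEGH}, the parameter $t$ is the current time, and edges may also be inserted, deleted or given new weight functions on-line. The parametric problem is the usual tool for optimizing a nonlinear combination of two costs over all spanning trees~\cite{Katoh}, as in the stochastic spanning tree problem~\cite{Ishii}.

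A graph with $n$ vertices and $m$ edges has $O(mn^{1/3})$ swaps~\cite{Dey}, and may have $\Omega(m\log n)$ of them~\cite{Epp21}. The known algorithms are much slower than these bounds suggest. Fern\'andez-Baca, Slutzki and Eppstein~\cite{FSE} compute all the swaps in $O(mn\log n)$ time, and Agarwal, Eppstein, Guibas and Henzinger~\cite{AEGH} spend $O(n^{2/3}\log n)$ expected time on each. Both results date from the 1990s; see~\cite{Epp21,survey} for recent accounts. It has remained open whether the polynomial overhead per swap can be removed. We show that it can, even in the kinetic setting.

The difficulty is that the next swap involves a tree edge and a non-tree edge whose cycle contains it, and that one swap may alter the cycles of almost all the non-tree edges. We would like to set aside most of the edges, on the grounds that each of them is heavier than some path joining its endpoints. But the lines $w=w_e(t)$ may cross $\Theta(m^2)$ times, and any crossing may invalidate such a path.

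Our approach resembles an idea of Vigneron and Yan~\cite{VY} for computing motorcycle graphs, where one also has to find a few significant vertices in an arrangement of lines. They do not handle all events in chronological order. Each motorcycle gets a {\em tentative track}, ending at a {\em target point} that halves the number of crossing points in question, and this halving leaves only logarithmically many targets per motorcycle on average. We treat an edge $f$ as a motorcycle that runs along its own line. At each endpoint of $f$, we pick at random one incident edge that is lighter than $f$, and the tentative track of $f$ ends where it meets the line of this edge. Of the crossing points between $f$ and the lighter incident edges, the track thus skips half on average. While $f$ is on its track, we slide its endpoints along the two chosen edges, into a graph with fewer vertices. An edge that cannot be moved in this way is kept, and is only reconsidered later, in a batch. After $O(\log\log n)$ rounds, few edges are left. Appendix~\ref{sec:example} gives an example.

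\subsection{Our results and comparison with previous work}

Our main tool is the procedure sketched above, which we call a {\em filter} (Section~\ref{sec:filter}). In a graph with $k$ vertices, it maintains a superset of the minimum spanning forest that can be reduced, on request, to expected size $O(k\log\log n)$. Its cost does not depend on how often the forest itself changes.

\paragraph{Kinetic minimum spanning trees.}
Starting from $m$ edges, we process $U$ updates and $K$ swaps in
\[
(m+U+K)\,2^{O(\sqrt{\log n}\log\log n)}
\]
expected time (Theorem~\ref{th:main}). The randomized bounds of Agarwal et al.~\cite{AEGH} per change are $O(n^{2/3}\log n)$ for general graphs, $O(n^{1/2}\log n)$ for minor-closed families, and $O(n^{1/4}\log n)$ for planar graphs without insertions or deletions. Our bound per change is smaller in all three cases. On the other hand, it is amortized, and unlike theirs it has no deterministic counterpart. We do not know whether polylogarithmic time is possible.

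\paragraph{Parametric minimum spanning trees.}
With $U=0$, our running time is within a factor $n^{o(1)}$ of the size of the input and output. By Dey's bound it is at most $mn^{1/3+o(1)}$, a factor $n^{2/3-o(1)}$ below the bound of~\cite{FSE}. We obtain the same bound for bicriterion spanning tree problems (Section~\ref{sec:param}).

\paragraph{Other ideas that we use.}
We borrow the notion of a tentative track from~\cite{VY}, but not the motorcycle graph algorithm itself, whose halving is deterministic. Moving an edge toward random centers along lighter edges is the clustering step of Baswana and Sen~\cite{BS}, and doubly exponential sampling rates appear in the work of Andoni et al.~\cite{Andoni}. We count crossings by the method of Clarkson and Shor~\cite{CS}. Hierarchies that alternate contraction and sparsification, and are rebuilt periodically, are well known for graphs whose weights do not move~\cite{Epp94,CKLPPS,MPY}.

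\subsection{Notation and preliminaries}\label{sec:notation}

The graph $G$ has $n$ vertices. It may have parallel edges, but at any time it is connected and has $n^{O(1)}$ edges. An {\em update} inserts or deletes one edge at the current time; to change a weight function, we insert a new copy of the edge and delete the old one. Time only moves forward. We work in the real-RAM model with random choices. Logarithms are binary, and $\Ot(\cdot)$ hides a factor $\log^{O(1)}n$.

We assume that the weight functions are distinct, that no two pairs of lines cross at the same time, and that no crossing happens at the start or at the time of an update. This can be enforced by symbolically adding $\varepsilon^i$ to the weight of the $i$th edge, in which case $K$ counts the swaps of the perturbed input. The order of the edges by weight then evolves by {\em transpositions} of two consecutive edges. In a transposition, the edge that becomes lighter is the one with smaller slope.

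Given a spanning tree $T$ and a non-tree edge $f$, we write $T[f]$ for the path in $T$ between the endpoints of $f$. We say that $f$ {\em covers} the edges of $T[f]$. The tree $T$ is minimum if and only if each of its edges is lighter than all the edges that cover it. So a transposition changes the MST exactly when it involves a tree edge $e$ and an edge $f$ that covers $e$, and then the new MST is $T-e+f$.

As is usual for kinetic data structures~\cite{BGH}, a {\em certificate} is a statement that one edge is lighter than another. All our certificates are stored in one priority queue, by failure time. We never see the transpositions that violate no certificate. We will use the following structure, which is described in Section~\ref{sec:tournament}.

\begin{lemma}[Kinetic heap]\label{lem:heap}
Consider a set of edges with fixed, distinct keys. It is initially empty, and undergoes $N$ insertions and any number of deletions as time passes. Then its lightest edge changes $O(N\log^2n)$ times, and can be maintained in $\Ot(N)$ total time. Given an edge $f$, we can find in $O(\log n)$ time the edge with smallest key among those that are currently lighter than $f$. The symmetric statements hold for the heaviest edge.
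\end{lemma}

\section{Algorithm for Filtering Edges}\label{sec:filter}

An edge of a multigraph is {\em redundant} if its endpoints are joined by a path of lighter edges. In particular, loops are redundant. In this section, $F$ is a multigraph with linear edge weights on a fixed set of $k$ vertices, where $k=n^{O(1)}$ is a power of two and $k\geq4$. Initially $F$ has no edges. It undergoes insertions, deletions, and requests that we call {\em cleanings}. A {\em filter} maintains a set $H$ of edges of $F$ such that all the other edges are redundant. We only ask that $H$ be small just after a cleaning.

\subsection{Algorithm description}

The filter consists of {\em stages} $j=0,\dots,J$, where $J=\lceil\log\log 2k\rceil$. Stage $j$ holds a multigraph $F_j$ on a vertex set $V_j$ of size
\[
k_j=\max\bigl(1,\;2k/2^{2^j}\bigr).
\]
Thus $k_0=k$, $k_J=1$, and $k_j^2/k_{j+1}\leq 2k$ for $j<J$. We set $F_0=F$. Each edge of $F_{j+1}$ is an edge of $F_j$, with the same weight function but with new endpoints. The last stage only contains loops, and does nothing. We now describe stage $j<J$.

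At initialization, we draw a uniformly random permutation of $V_j$. Its first $k_{j+1}$ vertices are the {\em centers}, and they form $V_{j+1}$.

The edges of $F_j$ between two given distinct vertices are stored in a kinetic heap, and the lightest of them is {\em active}. A maximal period during which an edge is active is a {\em run}. We regard two runs of the same edge as different objects.

Let $\Lambda_x$ denote the set of active edges incident to a vertex $x$. Their other endpoints, which we call their {\em far ends}, are distinct. We store $\Lambda_x$ in a kinetic heap, where the key of an edge is the position of its far end in the permutation. For $f\in\Lambda_x$, the {\em leader} of $f$ at $x$ is the edge with smallest key among the edges of $\Lambda_x$ that are lighter than $f$. It is undefined if there is no such edge. We do not maintain the leaders, but Lemma~\ref{lem:heap} allows us to find one when we need it.

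To {\em examine} an active edge $f=xy$, we remove it from $F_{j+1}$ if it is there, and we find its leaders at $x$ and at $y$. There are two cases.
\begin{itemize}
\item[(a)] Both leaders exist, and their far ends $x'$ and $y'$ are centers. Then the leaders become the {\em guards} of $f$, and we insert $f$ into $F_{j+1}$ with endpoints $x'$ and $y'$. We create two certificates, stating that the guards are lighter than $f$. The {\em tentative track} of $f$ follows its line until it first meets the line of a guard. This point, if it exists, is the {\em target point} of $f$.
\item[(b)] Otherwise, $f$ has no guards, and we say that it is {\em exposed} at stage $j$.
\end{itemize}
The outcome remains in force until $f$ is examined again or its run ends. When the run ends, $f$ is removed from $F_{j+1}$ or ceases to be exposed. We examine an active edge $f$ in the following situations only:
\begin{itemize}
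\item[(1)] Its run has just started.
\item[(2)] It has reached its target point, or the run of one of its guards has ended. (Each active edge keeps a list of the edges that it guards.)
\item[(3)] It is exposed, and a cleaning has been requested.
\end{itemize}
So an edge keeps its guards when its leaders change, and an exposed edge may wait long after guards have become available.

After each operation or certificate failure, we go through the stages in increasing order. Stage $j$ first applies the transposition, if any, to its heaps. Then it applies the deletions and insertions that it has received, and finally it performs the examinations that are due. When an active edge is replaced by a parallel edge, we remove the former from the sets $\Lambda_x$ before adding the latter. The set $H$ consists of the edges that are exposed at some stage.

\subsection{Proof of correctness}

\begin{lemma}\label{lem:redundant}
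Every edge of $F$ that is not in $H$ is redundant.
\end{lemma}
\begin{proof}
We show, by downward induction on $j$, that an edge $f=xy$ of $F_j$ that is not exposed at any stage $j'\geq j$ is redundant in $F_j$. This is clear for a loop, which settles the case $j=J$. If $f$ is not a loop and is not active, then it has a lighter parallel edge.

Otherwise $f$ has guards $xx'$ and $yy'$, and it joins $x'$ to $y'$ in $F_{j+1}$. By induction, $x'$ and $y'$ are joined in $F_{j+1}$ by a path of edges lighter than $f$. We replace each edge $g$ of this path with three edges of $F_j$: one guard of $g$, then $g$, then its other guard. By Rule~(2), an edge is always heavier than its guards. So we obtain a walk from $x'$ to $y'$ in $F_j$ whose edges are lighter than $f$. The guards of $f$ extend it to a walk from $x$ to $y$.
\end{proof}

\subsection{Analysis}

\begin{theorem}\label{th:filter}
Suppose that a filter receives a sequence of operations that is independent of its random choices, and contains $N$ insertions and $q$ cleanings. Then, for some $\gamma=(\log n)^{O(\log\log n)}$:
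\begin{itemize}
\item[(i)] just after each cleaning, the expected size of $H$ is $O(k\log\log n)$;
\item[(ii)] the expected number of times an edge enters $H$, summed over all edges, is at most $\gamma N$;
\item[(iii)] the expected running time is $\Ot(\gamma N+(q+1)k)$.
\end{itemize}
\end{theorem}

The operations received by stage $j$ depend only on the input and on the earlier stages. When we study stage $j$, we condition on these. The evolution of each set $\Lambda_x$ is then fixed, and only the keys are random.

We begin with (i). After a cleaning, every exposed edge $f$ has just been examined. As centers come first in the permutation, $f$ has an endpoint $x$ such that no edge of $\Lambda_x$ lighter than $f$ has a center as its far end. Let $\rho=k_{j+1}/k_j$. The probability that $r$ given distinct vertices include no center is at most $(1-\rho)^r$. Hence the expected number of edges exposed at stage $j$ is at most
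\[
k_j\sum_{r\geq0}(1-\rho)^r=k_j^2/k_{j+1}\leq 2k,
\]
and (i) follows by summing over the stages.

Call an examination {\em idle} if it is due only to Rule~(3) and leaves the edge exposed. We have just shown that the expected number of idle examinations is at most $2kJq$. Every insertion into $F_{j+1}$, and every entry into $H$, is caused by a non-idle examination. The running time of a stage is $\Ot(1)$ for each vertex, each insertion and each examination. So it remains to count the non-idle examinations.

Consider two consecutive examinations of $f$ in the same run, the second of which is not idle. If the first one gave guards to $f$, then they were its leaders, and at the second one, one of them is no longer a leader. If the first one left $f$ exposed, then the second one has a different outcome, and the outcome is determined by the two leaders. In both cases, a leader of $f$ has changed in between. (We count ``undefined'' as a possible value of a leader.) The next lemma, which is our halving argument, shows that this rarely happens.

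\begin{lemma}\label{lem:leaders}
Let $M$ be the number of runs of edges incident to $x$ at stage $j$. The expected total number of changes of leader at $x$, during all these runs, is $O(M\log^3n)$.
\end{lemma}
\begin{proof}
We view $\Lambda_x$ as a list sorted by increasing weight. It has fewer than $k$ elements, and it evolves by at most $2M$ insertions and deletions, and by transpositions.

Suppose that an edge $g$ is inserted or deleted. Let $f$ be a heavier edge of the list, and let $r$ be the number of edges that precede $f$ when $g$ is present. The leader of $f$ changes only if $g$ has the smallest key among these $r$ edges. Their far ends are distinct, so this has probability $1/r$. Different edges $f$ have different values of $r$. So insertions and deletions cause $O(M\log k)$ changes in expectation.

Say that a transposition has {\em depth} $r$ if it exchanges the $r$th and $(r+1)$th edges of the list. It can only affect the leaders of these two edges. For each of them, the set of preceding edges gains or loses one element, and the larger of the two sets has size $r$. So the transposition causes at most $2/r$ changes in expectation.

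Let $X_r$ be the number of transpositions of depth at most $r$. To bound it, we select each run independently with probability $p=1/r$. Consider a transposition of depth at most $r$. With probability at least $p^2(1-p)^{r-1}\geq p^2/3$, its two runs are selected and no run that precedes them is selected. In this case, it changes the lightest selected edge. By Lemma~\ref{lem:heap}, the expected number of such changes is $O(pM\log^2n)$. Therefore $X_r=O(rM\log^2n)$.

The transpositions whose depth is in $(r/2,r]$ thus cause at most $4X_r/r=O(M\log^2n)$ changes of leader in expectation. We conclude by summing over $r=1,2,4,\dots,k$.
\end{proof}

Let $N_j$ be the number of insertions into $F_j$, and let $A_j$ be the number of non-idle examinations at stage $j$. By Lemma~\ref{lem:heap}, there are $O(N_j\log^2n)$ runs at this stage. So Lemma~\ref{lem:leaders} yields $\Ex[A_j]\leq c\log^5n\cdot\Ex[N_j]$ for some constant $c$. Since $N_0=N$ and $N_{j+1}\leq A_j$, we have $\Ex[A_j]\leq(c\log^5n)^{j+1}N$. As $J=O(\log\log n)$, this proves (ii) and (iii), and completes the proof of Theorem~\ref{th:filter}.

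\section{Auxiliary Data Structures}

We now present the kinetic heaps used above, and three structures that will connect filters to the spanning tree.

\subsection{Kinetic tournaments}\label{sec:tournament}

A {\em tournament}~\cite{BGH} is a binary tree in which some leaves hold edges, all distinct. The {\em winner} of such a leaf is its edge. Each internal node has a fixed set of {\em entrants}, chosen among those of its children that have a winner. If this set is not empty, the winner of the node is the lightest of the winners of its entrants. A node with two entrants also has a {\em loser}, and a certificate that compares the winner with the loser. We may restructure a tournament by destroying some nodes, together with all their ancestors, and then creating new nodes. The surviving nodes keep their children and their entrants.

The potential argument below is known from the analysis of kinetic segment trees in the programming contest literature, where it is usually credited to Baitian Li.

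\begin{lemma}\label{lem:tournament}
If the height of a tournament never exceeds $h$, and $C$ nodes are created in total, then at most $hC$ certificates fail. Each failure affects only one node and its ancestors.
\end{lemma}
\begin{proof}
Call a node {\em unstable} if its loser has a smaller slope than its winner. Let $\Phi$ be the sum of $h+1-\mathrm{height}(\nu)$ over the unstable nodes $\nu$. Creating a node increases $\Phi$ by at most $h$, and destroying a node does not increase it.

Suppose that $f$ becomes lighter than $e$, where $e$ is the winner and $f$ is the loser of $\nu$. No other node compares these two edges. As $f$ has the smaller slope, $\nu$ was unstable and becomes stable. The edges $e$ and $f$ are consecutive in the order, so they compare in the same way with every other edge. Hence $f$ replaces $e$ as the winner of a chain of ancestors of $\nu$, and as the loser of at most one ancestor $\mu$. Decreasing the slope of its winner cannot make a node unstable. So only $\mu$ can become unstable, and since $\mu$ is higher than $\nu$, the potential $\Phi$ decreases by at least $1$.
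\end{proof}

To prove Lemma~\ref{lem:heap}, we store the edges at the leaves of a balanced search tree, sorted by key, and we let all children be entrants. An insertion or a deletion replaces $O(\log n)$ nodes. So there are $O(N\log^2n)$ failures, each of which is handled in $\Ot(1)$ time. The lightest edge changes only at a failure, an insertion or a deletion. To answer a query $f$, we walk down from the root, moving to the leftmost child whose winner is lighter than $f$. Negating the weights gives the statements about heaviest edges.

\subsection{Robust filters}

A filter is {\em robust} if, for every edge $f=xy$ outside $H$ and every vertex $c\notin\{x,y\}$, some path of edges lighter than $f$ joins $x$ to $y$ and avoids $c$. As in the construction of fault-tolerant spanners~\cite{DK}, we achieve this by working in several induced subgraphs.

\begin{lemma}\label{lem:robust}
Theorem~\ref{th:filter} holds for robust filters, with the bound $\Ot(k)$ in (i).
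\end{lemma}
\begin{proof}
We identify the vertices with the strings of $\log k$ bits. For any two positions $s,s'$ and any two bits $\alpha,\beta$, we run a filter on the edges whose endpoints are both in $\{v: v_s=\alpha\text{ or }v_{s'}=\beta\}$. Let $H$ be the union of the outputs of these $4\log^2k$ filters. Given $x$, $y$ and $c$, choose $s$ and $s'$ such that $x_s\neq c_s$ and $y_{s'}\neq c_{s'}$. With $\alpha=x_s$ and $\beta=y_{s'}$, the set above contains $x$ and $y$, but not $c$. Lemma~\ref{lem:redundant}, applied to this filter, gives the path.
\end{proof}

\subsection{Top trees}

Let $T$ be a spanning tree of $G$. An {\em exchange} replaces an edge of $T$ with an edge that covers it. We keep $T$ in a dynamic tree~\cite{ST}, so that we can test in $O(\log n)$ time whether an edge is on the path between two given vertices.

We attach to each vertex $v$ a weightless pendant edge $\pi_v$, and we denote the resulting tree by $T^+$. A {\em boundary vertex} of a set of edges of $T^+$ is a vertex incident to edges of $T^+$ both inside and outside the set. A {\em top tree} is a binary tree whose nodes are connected sets of edges with at most two boundary vertices. Its leaves are the single edges, its root is $T^+$, and each internal node is the disjoint union of its two children. Alstrup et al.~\cite{AHLT} showed how to maintain deterministically a top tree of height $O(\log n)$, so that an exchange takes $O(\log n)$ time, and destroys and creates $O(\log n)$ nodes. The ancestors of a destroyed node are destroyed, and the surviving nodes keep their children. We regard a leaf as surviving as long as its edge is in $T^+$.

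The {\em spine} of a node $D$ is the path between its two boundary vertices, and is empty if $D$ has fewer than two. It contains no pendant edge. After an exchange, we also replace with new copies all the proper ancestors of $\pi_x$, for each endpoint $x$ of the two exchanged edges. If such a vertex $x$ belongs to a surviving internal node, then it is a boundary vertex both before and after the exchange. So the spine of a node does not change during its lifetime.

\begin{lemma}\label{lem:spine}
Let $D$ be a node of the top tree. Let $Q$ be either the spine of the parent of $D$, or the path $T[uv]$ of a non-tree edge such that $\pi_u,\pi_v\notin D$. Then the set of edges $Q\cap D$ is either empty or equal to $\spine(D)$.
\end{lemma}
\begin{proof}
As $D$ is connected, $Q\cap D$ is a path. Assume that it is not empty. Each of its two ends is incident to an edge outside $D$: the next edge of $Q$, an edge outside the parent of $D$, or one of $\pi_u,\pi_v$. So these ends are the boundary vertices of $D$.
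\end{proof}

Let $\heavy(D)$ be the heaviest edge of $\spine(D)$, if the spine is not empty. By Lemma~\ref{lem:spine}, the spine of an internal node is the union of the spines of some of its children, which we identify using the dynamic tree. Taking these children as entrants, the top tree becomes a tournament for heaviest edges. By Lemma~\ref{lem:tournament}, during a sequence of $X$ exchanges, the edges $\heavy(D)$ change $\Ot(n+X)$ times in total, and we maintain them in $\Ot(n+X)$ time.

We can also find the heaviest edge of $T[uv]$ in $\Ot(1)$ time. There are $O(\log n)$ maximal nodes $D$ that contain neither $\pi_u$ nor $\pi_v$. By Lemma~\ref{lem:spine}, the answer is the heaviest of their edges $\heavy(D)$ that lie on $T[uv]$.

\subsection{Watch lists}

A {\em watch list} is a set of non-tree edges attached to a node $D$ whose spine is not empty. These edges need not cover the spine.

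\begin{lemma}\label{lem:watch}
We can maintain a watch list so that any transposition between $\heavy(D)$ and an edge of the list violates a certificate. It takes $\Ot(1)$ amortized time for each edge added to the list, and for each change of $\heavy(D)$.
\end{lemma}
\begin{proof}
We use two kinetic heaps. One gives the lightest of the edges heavier than $\heavy(D)$, and the other gives the heaviest of the remaining edges. Two certificates compare these edges with $\heavy(D)$, and when one fails, we move the edge to the other heap. A transposition involves consecutive edges, so none is missed, and a transposition within the spine moves no edge. As the spine is fixed, the set of times at which an edge $f$ is heavier than all its edges is an intersection of intervals, and hence an interval. So $f$ moves at most twice.
\end{proof}

\section{Application to Minimum Spanning Trees}\label{sec:mst}

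If few exchanges have happened since some moment, then $T$ consists of few pieces that have stayed intact. We handle the edges within each piece using watch lists, and we apply a filter to the graph whose vertices are the pieces. The edges that remain are passed to a structure of the same kind, which is smaller and can thus be rebuilt more often.

\subsection{Algorithm description}

Let $z\geq2$ be an integer, to be chosen later. Let $L=\lceil\log_zn\rceil$ and $p_i=z^{L-i}$. We use {\em levels} $i=0,\dots,L$, which share one top tree. They are all built at the start, after we compute the initial MST. Level $0$ is never rebuilt, and level $i\geq1$ is rebuilt just after every $p_i$th exchange. The period from one construction of a level to the next is a {\em phase}.

A node of the top tree is {\em $i$-old} if it existed at the beginning of the current phase of level $i$. The descendants of an $i$-old node are $i$-old. The {\em chunk} $C_i(v)$ of a vertex $v$ is the highest $i$-old node that contains $\pi_v$. Distinct chunks of a level have no edge in common. At the beginning of a phase, the root is the only chunk, and thus it is always the only chunk at level $L$.

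Any later chunk was a child of an $i$-old node that has been destroyed. We number the initial root, and then these children as they appear. At most
\[
n_i=O\bigl(\min(n,\;p_i\log n)\bigr)
\]
numbers are used in a phase, where we take $n_i\geq4$ to be a power of two. (For $i=0$, note that $p_0\geq n$.)

Level $i$ stores a set $E_i$ of non-tree edges, and a robust filter with $n_i$ vertices, which makes new random choices in each phase. Each edge $uv\in E_i$ appears in this filter with endpoints $C_i(u)$ and $C_i(v)$. When a chunk is destroyed, we delete its incident edges from the filter, including the loops, and we reinsert them with their new endpoints. Let $H_i$ be the output of the filter. The sets $E_i$ obey the following rules.
\begin{itemize}
\item The set $E_0$ consists of all the non-tree edges.
\item To build level $i\geq1$, we discard its contents, clean the filter of level $i-1$, and add all the edges of $H_{i-1}$ to $E_i$.
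\item During a phase, we add to $E_i$ any edge of $H_{i-1}$ that is not yet in $E_i$. An edge is removed from $E_i$ only when it enters $T$ or is deleted from $G$.
\end{itemize}
We always update the levels in increasing order, after which $H_i\subseteq E_{i+1}$ for all $i<L$.

Each node with a nonempty spine has one watch list per level. When we add an edge $f=uv$ to $E_i$, we visit the $O(\log n)$ internal $i$-old nodes that contain $\pi_u$ or $\pi_v$, and we put $f$ in the level-$i$ watch lists of their children. It stays in such a list until it leaves $E_i$, the phase ends, or the node that owns the list is destroyed.

Exchanges are performed in three situations. (See also Appendix~\ref{sec:pseudocode}.)
\begin{itemize}
\item[(1)] Some certificates fail, because an edge $f$ becomes lighter than an edge $e$. We first repair the structures that own them. Then, if $e\in T$, $f\notin T$ and $f$ covers $e$, we exchange $e$ and $f$.
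\item[(2)] An edge $f$ is inserted. We add it as a non-tree edge. If it is lighter than the heaviest edge $e$ of $T[f]$, we exchange $e$ and $f$.
\item[(3)] A tree edge $e$ is deleted. We scan the watch lists of all the nodes that contain $e$, and we find in them the lightest edge $f$ that covers $e$. We exchange $e$ and $f$, and then remove $e$ as a non-tree edge.
\end{itemize}

\subsection{Proof of correctness}

\begin{lemma}\label{lem:main}
Let $e$ be a tree edge, and let $f$ be the lightest edge that covers $e$. Then $f$ is in a watch list of a node $D$ such that $e\in\spine(D)\subseteq T[f]$.
\end{lemma}
\begin{proof}
Let $f=uv$, and let $i$ be the largest index such that $f\in E_i$. We claim that $e$ belongs to $C_i(u)$ or to $C_i(v)$. This is clear if $i=L$. So suppose that $i<L$ and that the claim is false.

Removing $e$ splits $T^+$ into two sides. At most one chunk of level $i$ contains $e$. Any other chunk $C_i(x)$ is connected and contains $\pi_x$, so it lies entirely on the same side as $x$. In particular, $C_i(u)$ and $C_i(v)$ are on opposite sides. Since $f\notin E_{i+1}$, we have $f\notin H_i$. As the filter is robust, it contains a path from $C_i(u)$ to $C_i(v)$ whose edges are lighter than $f$, and which avoids the chunk containing $e$, if there is one. Some edge of this path joins two chunks on opposite sides. This edge covers $e$ and is lighter than $f$, a contradiction.

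Now let $D$ be the highest node that contains $e$ and contains neither $\pi_u$ nor $\pi_v$. By Lemma~\ref{lem:spine}, we have $e\in\spine(D)\subseteq T[f]$. The parent $P$ of $D$ is the lowest node that contains $e$ and one of $\pi_u,\pi_v$. By the claim, $P$ is a chunk of level $i$ or a descendant of one, so it is $i$-old. Hence $P$ has existed throughout the current phase, and $f$ was put in the watch list of $D$ when it was added to $E_i$.
\end{proof}

We can now check, by induction, that $T$ is always the MST. The insertion of an edge and the deletion of a non-tree edge are handled by the standard rules. When a tree edge is deleted, it must be replaced by the lightest edge that covers it, and by Lemma~\ref{lem:main}, our scan finds this edge.

Finally, consider a transposition between a tree edge $e$ and an edge $f$ that covers it. Just before it happens, $T$ is minimum and $f$ immediately follows $e$ in the order. So $f$ is the lightest edge that covers $e$, and $e$ is the heaviest edge of $T[f]$. The node $D$ given by Lemma~\ref{lem:main} therefore satisfies $\heavy(D)=e$. By Lemma~\ref{lem:watch}, a certificate fails, and we perform the swap.

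\subsection{Analysis}

\begin{theorem}\label{th:main}
Consider a connected graph with $n$ vertices and initially $m$ edges, whose weights are linear functions of time. We can maintain its minimum spanning tree on-line, through $U$ updates and $K$ swaps, in expected time
\[
(m+U+K)\,2^{O(\sqrt{\log n}\log\log n)}.
\]
The tree is correct for every outcome of the random choices.
\end{theorem}
\begin{proof}
Let $S=m+U+K$, so that $S\geq n-1$. The number $X$ of exchanges is at most $U+K$.

The sequence of exchanges is determined by the input. So are the top trees, the phases, the chunks and the times of the cleanings. We order simultaneous operations by a fixed rule. The operations received by the filter of level $i$ then depend only on the input and on the random choices of levels $0,\dots,i-1$. After conditioning on these, we may apply Lemma~\ref{lem:robust} to each phase of level $i$.

Let $I_i$ be the number of additions to $E_i$ over all phases. We have $I_0\leq m+U+X=O(S)$. During a phase, the chunk of a vertex can only move down in the top tree that existed when the phase began. So each addition causes $O(\log n)$ insertions into the filter. Hence the expected number of entries into $H_i$ is at most $\Gamma\,\Ex[I_i]$, for some $\Gamma=(\log n)^{O(\log\log n)}$ with $\Gamma\geq2$.

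An addition to $E_{i+1}$ is due either to an entry into $H_i$, or to a construction of level $i+1$. There are at most $1+X/p_{i+1}$ constructions. Each of them follows a cleaning, and thus adds $\Ot(n_i)$ edges in expectation. As $n_i=O(n)$ and $n_i/p_{i+1}=O(z\log n)$, we have
\begin{equation}\label{eq:rebuild}
(1+X/p_{i+1})\,n_i=\Ot(zS).
\end{equation}
It follows that $\Ex[I_{i+1}]\leq\Gamma\,\Ex[I_i]+\Ot(zS)$, and so $\Ex[I_i]=\Ot(z\Gamma^iS)$.

We now add up the costs. The filters of level $i$ take $\Ot(\Gamma\,\Ex[I_i])$ expected time, plus $\Ot(n_i)$ for each phase and each cleaning. The latter terms sum to $\Ot(zS)$, by~\eqref{eq:rebuild} when $i<L$, and because $n_L=O(\log n)$ when $i=L$. The top tree takes $\Ot(S)$ time. Level $i$ makes $O(I_i\log n)$ additions to watch lists, so by Lemma~\ref{lem:watch}, its lists take $\Ot(I_i+S)$ time. The lists that we scan when a tree edge $e$ is deleted belong to nodes that contain $e$. These nodes are destroyed immediately afterwards, so each entry is scanned at most once.

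Altogether, the expected running time is $\Ot(z\Gamma^{L+1}S)$. We choose $z=\lceil 2^{\sqrt{\log n}\log\log n}\rceil$. Then $L+1=O(\sqrt{\log n}/\log\log n)$, and since $\log\Gamma=O((\log\log n)^2)$, the bound follows.
\end{proof}

The trees that we report do not depend on our random choices. So the theorem also holds when each update is chosen after seeing the earlier trees.

\subsection{Parametric and bicriterion spanning trees}\label{sec:param}

To solve the parametric problem, we start at $t=-\infty$, where the edges are ordered by decreasing slope and then by intercept, and we let time run with no updates. Dey~\cite{Dey} proved that the number of swaps is $O(mn^{1/3})$. So Theorem~\ref{th:main} has the following consequence.

\begin{corollary}\label{cor:param}
The sequence of the $K$ swaps of the parametric minimum spanning tree of a graph with $n$ vertices and $m$ edges can be computed in $(m+K)\,n^{o(1)}$ expected time, which is at most $mn^{1/3+o(1)}$.
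\end{corollary}

The second bound needs no general position assumption. Indeed, Dey's bound applies to the perturbed input, and the perturbed sequence contains, for each $t$, a tree that is minimum for the original weights.

Suppose now that $a_e$ and $b_e$ are two costs, and let $a(T)$ and $b(T)$ be their sums over a spanning tree $T$. A quasiconcave function attains its minimum over the points $(a(T),b(T))$ at a vertex of their convex hull. Each such vertex is the only point that minimizes $t\,a(T)+b(T)$, or the only one that maximizes it, for some $t$. So it is found by running our algorithm on the weights $w_e$ and $-w_e$. With this well-known reduction~\cite{Katoh,Epp21}, we obtain:

\begin{corollary}
Let $\varphi$ be a quasiconcave function of two variables that can be evaluated in constant time. A spanning tree that minimizes $\varphi(a(T),b(T))$ can be found in $mn^{1/3+o(1)}$ expected time. For positive costs, this applies to the product $a(T)\,b(T)$ and to $a(T)+\sqrt{b(T)}$.
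\end{corollary}

\appendix

\section{Pseudocode}\label{sec:pseudocode}

The two procedures below show the order in which the steps of Section~\ref{sec:mst} are carried out. Adding an edge to $E_i$, or removing it, includes updating the filter and the watch lists of level $i$. The edges of $H_{i-1}\setminus E_i$ are found among those that have just entered $H_{i-1}$.

\medskip
\begin{algorithmic}[1]
\Procedure{Advance}{$t$}
  \While{some certificate fails before time $t$}
    \State Move to the first failure, where an edge $f$ becomes lighter than an edge $e$.
    \State Repair the edges $\heavy(D)$ and the watch lists.
    \For{$i=0,\dots,L$}
      \State Repair filter $i$. If $i\geq1$, add $H_{i-1}\setminus E_i$ to $E_i$.
    \EndFor
    \If{$e\in T$, $f\notin T$ and $e\in T[f]$}
      \State \Call{Exchange}{$e,f$}
    \EndIf
  \EndWhile
\EndProcedure
\Statex
\Procedure{Exchange}{$e,f$}
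  \State Remove $f$ from every set $E_i$.
  \State Replace $e$ with $f$ in the dynamic tree and in the top tree.
  \For{$i=0,\dots,L$}
    \If{$i\geq1$ and $p_i$ divides the number of exchanges so far}
      \State Discard level $i$, clean filter $i-1$, and build level $i$ from $H_{i-1}$.
    \Else
      \State Reinsert in filter $i$ the edges incident to a destroyed chunk.
      \State If $i=0$, add $e$ to $E_0$. Otherwise, add $H_{i-1}\setminus E_i$ to $E_i$.
    \EndIf
  \EndFor
\EndProcedure
\end{algorithmic}

\section{Example}\label{sec:example}

We illustrate the choice of guards at a single vertex $x$. At time $0$, let $\Lambda_x$ consist of an edge $f$ of weight $0$, and of edges $g_1,\dots,g_r$ whose far ends are centers, where $g_i$ has weight $t-i$. So $f$ is the heaviest edge, and its line meets the line of $g_i$ at time $i$.

If $f$ were always guarded by the edge just below it, then it would stop at all $r$ crossing points. If each edge were guarded by the lightest one, then deleting $g_r,g_{r-1},\dots,g_1$ in turn, before time $1$, would cause $\Theta(r^2)$ changes of guards. With our rule, the first target point of $f$ is uniformly distributed among the $r$ crossing points, the next one is uniformly distributed among those that remain, and so on. The expected number of target points is $1+1/2+\dots+1/r=O(\log r)$. The sequence of deletions above also causes only $O(\log r)$ changes per edge in expectation.

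\end{document}
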